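\documentclass[a4paper,11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[scale=0.75,hcentering]{geometry}
\usepackage{cite,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Open Problem}
\newcommand{\tens}[1]{\boldsymbol{#1}}
\newcommand{\set}[1]{\mathcal{#1}}
\newcommand{\eqdef}{\mathrel{\triangleq}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\br}{\underline{r}}
\newcommand{\bs}{\underline{s}}
\DeclareMathOperator{\Sym}{\mathsf{Sym}}
\DeclareMathOperator{\Span}{\mathsf{span}}
\DeclareMathOperator{\tr}{\mathsf{tr}}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
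\title[Border Rank and Comon's Conjecture for General Tensors]
{The Border Rank Version of Comon's Conjecture Fails for General Symmetric Tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Sym^m(\CC^n)$ be the space of symmetric tensors of order $m\ge3$ and dimension $n$, and set $g=\lceil\binom{n+m-1}{m}/n\rceil$.
A general tensor in this space is not a limit of sums of fewer than $g$ symmetric rank-one tensors.
First, we prove that there is a constant $c_m>0$ such that, for all sufficiently large $n$, every tensor in $\Sym^m(\CC^n)$ has CP border rank at most $(1-c_m)g$.
The border rank version of Comon's conjecture therefore fails on a dense Zariski-open set, by a constant factor, in every order.
Second, we show that for general tensors of symmetric rank $k$ the two border ranks agree exactly up to a threshold in $k$, which has the order of $g$.
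Third, for infinitely many $n$, we obtain a nonempty open set of real symmetric tensors whose real CP border rank is smaller than their real symmetric border rank by a constant factor.
The construction uses orthonormal frames over finite fields.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Tensor ranks and border ranks}
Let $\FF\in\{\RR,\CC\}$ and $m\ge3$. The field is $\CC$ unless $\RR$ is specified.
The \emph{CP rank} $r(\tens T)$ of $\tens T\in(\FF^n)^{\otimes m}$ is the least number of tensors $a_1\otimes\cdots\otimes a_m$ with sum $\tens T$.
For $\tens S$ in the subspace $\Sym^m(\FF^n)$ of symmetric tensors, the \emph{symmetric rank} $s(\tens S)$ is the least number of multiples of powers $v^{\otimes m}$ with sum $\tens S$.
The \emph{CP border rank} and the \emph{symmetric border rank} count the terms needed for arbitrarily accurate approximation:
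\begin{align*}
\br(\tens T)&\eqdef\min\{N:\tens T\text{ is a limit of tensors of CP rank at most }N\},\\
\bs(\tens S)&\eqdef\min\{N:\tens S\text{ is a limit of symmetric tensors of symmetric rank at most }N\}.
\end{align*}
Both are subadditive, and $\br(\tens S)\le\bs(\tens S)$.

\emph{Comon's conjecture} \cite{CGLM} is the assertion $r(\tens S)=s(\tens S)$.
Its \emph{border rank version} is the assertion $\br(\tens S)=\bs(\tens S)$; see \cite{BGL}, \cite[Section~5.7.2]{Landsberg}, and \cite[Problem~25]{Shitov18}.
The first assertion is false.
The construction proposed in \cite{Shitov18} contained an error \cite{Draisma}, but counterexamples have since been given over $\RR$ \cite{Shitov20,WS} and over $\CC$ \cite{Shitov24,Lovitz}.
Li \cite{Li} recently found a real Hankel tensor of order four and dimension four with $r=10$ and $s=11$, and showed that its direct sums have unbounded gap $s-r$.
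All these tensors are specially constructed, so they leave open what happens for a tensor chosen at random.

\subsection{General symmetric tensors and related work}
Put
\begin{equation}\label{eq:g}
D\eqdef\dim\Sym^m(\CC^n)=\binom{n+m-1}{m},\qquad g\eqdef\lceil D/n\rceil.
\end{equation}
The set $\sigma_k\eqdef\{\tens S\in\Sym^m(\CC^n):\bs(\tens S)\le k\}$ is an irreducible variety of dimension at most $nk$.
A property holds for a \emph{general} point of an irreducible variety if it holds on a nonempty Zariski-open subset.
Thus a general symmetric tensor has $\bs\ge g$.
By the Alexander--Hirschowitz theorem \cite{AH}, it has $\bs=s=g$, apart from four exceptional pairs $(m,n)$.

Flattenings show that a general tensor of $\sigma_k$ has $\br=r=k$ for $k\le\binom{n-1+\lfloor m/2\rfloor}{\lfloor m/2\rfloor}$.
Refinements for CP rank appear in \cite{COV,BBCG,CMM}.
Casarotti, Massarenti, and Mella \cite{CMM} state the expectation that Comon's conjecture is true for a general symmetric tensor.
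The two border ranks are known to agree for cubic surfaces \cite{Seigal} and for several classes of tensors of minimal border rank \cite{MV}.

There is a natural reason to expect equality for general tensors.
A symmetric term has $n$ parameters, and a nonsymmetric term has about $mn$.
However, a sum of nonsymmetric terms has to match $n^m$ entries, which is about $m!\,D$.
The extra parameters are outnumbered by the extra conditions.
We show that this heuristic gives the wrong answer for border rank.

\subsection{Contributions}
Our results have three parts.
First, for each $m\ge3$ and all large $n$, every symmetric tensor has CP border rank at most $(1-c_m)g$, where $c_m>0$ depends only on $m$ (Theorem~\ref{thm:bound}).
Hence almost every symmetric tensor violates the border rank version of Comon's conjecture (Corollary~\ref{cor:general}).
Second, for general tensors of symmetric rank $k$, equality holds up to a threshold of order $n^{m-1}$ and fails beyond it (Theorem~\ref{thm:threshold}).
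Third, real counterexamples fill an open set in infinitely many dimensions (Theorem~\ref{thm:real}).
The constant $c_m$ that we obtain is very small.
Our method uses limits in an essential way, and it does not decide whether $r=s$ for a general tensor.

The idea of the proof is as follows.
The tangent space at a power $v^{\otimes m}$ lets us place an arbitrary vector next to $v^{\otimes(m-1)}$ in each of the $m$ modes.
Normally all $m$ modes are needed to produce a symmetric tensor.
We construct a configuration of powers, grouped into blocks, that has two properties.
It wastes almost none of its $n$ parameters per term.
Yet for a small positive fraction of the blocks, one mode is enough, because the other blocks restore the symmetry.
In such a block the unused modes allow $\kappa-1$ nonsymmetric terms to replace $\kappa$ powers.
We then show that general powers complete the configuration with a negligible loss.

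Several ingredients have precedents.
Cancelling the leading term of a perturbed decomposition is a classical device for border rank \cite{Schonhage}.
Inserting a vector in a single mode is also the source of the savings in \cite{Shitov18,Lovitz} and in the interpolation bound of \cite{Li}.
Our vectors with quadratic phases are stabilizer states, whose tensor powers are known to be invariant under finite isometry groups \cite{GNW}.
The eigenvalue estimate in Lemma~\ref{lem:independent} is the usual one for polarity graphs; compare \cite{AK}.
Lemma~\ref{lem:stationary} is a version of the stationarity argument of \AA dlandsvik \cite{Adlandsvik} and of Taveira Blomenhofer and Casarotti \cite{TBC}.
We prove each of these facts in the form that we use.

Section~\ref{sec:main} contains the statements, and Section~\ref{sec:tangent} collects general facts about tangent spaces.
Section~\ref{sec:frames} introduces frame tensors, from which Section~\ref{sec:subspace} builds a large subspace of small border rank.
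Section~\ref{sec:completion} completes this subspace by general powers.
The main results are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:conclusions} lists the remaining questions.

\section{Main results}\label{sec:main}

Throughout, $g$ is the number defined in \eqref{eq:g}.

\subsection{A border rank bound below the generic symmetric rank}

\begin{theorem}[Uniform CP border rank bound]\label{thm:bound}
For every $m\ge3$ there are $c_m>0$ and $n_m$ such that, for all $n\ge n_m$ and all $\tens S\in\Sym^m(\CC^n)$,
\[
\br(\tens S)\le(1-c_m)\,g.
\]
\end{theorem}

\begin{corollary}[General tensors are counterexamples]\label{cor:general}
Let $m\ge3$ and $n\ge n_m$. Every $\tens S\in\Sym^m(\CC^n)$ outside the proper subvariety $\sigma_{g-1}$ satisfies
\[
\bs(\tens S)-\br(\tens S)\ge c_m\,g\ge c_m\,\frac{n^{m-1}}{m!}.
\]
\end{corollary}

\subsection{The threshold for subgeneric ranks}

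\begin{theorem}[Threshold for border rank equality]\label{thm:threshold}
Let $m\ge3$ and $n\ge n_m$. There is an integer $k_*$ with
\[
\frac{\lfloor n/m\rfloor^m}{n}\le k_*\le(1-c_m)\,g
\]
such that, for $1\le k\le g$, a general tensor of $\sigma_k$ satisfies $\br=\bs$ if $k\le k_*$, and $\br<\bs$ if $k>k_*$.
\end{theorem}

\subsection{Open sets of real counterexamples}

\begin{theorem}[Stable real counterexamples]\label{thm:real}
For every $m\ge3$ there is $c_m'>0$ with the following property.
For infinitely many $n$, there is a nonempty Euclidean open subset of $\Sym^m(\RR^n)$ on which the real border ranks satisfy
\[
\br(\tens S)\le(1-c_m')\,g\qquad\text{and}\qquad\bs(\tens S)\ge g.
\]
\end{theorem}

\section{Tangent spaces and border rank}\label{sec:tangent}

Let $\set V=\FF^n$.
For $a\in\set V$ and $\tens w\in\set V^{\otimes(m-1)}$, let $\iota_j(a\otimes\tens w)$ be the tensor obtained by inserting $a$ in mode $j$.
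If $\tens w$ is symmetric, put
\[
a\cdot\tens w\eqdef\sum_{j=1}^m\iota_j(a\otimes\tens w)\in\Sym^m(\set V).
\]
The differential of $v\mapsto v^{\otimes m}$ at $v$ is $a\mapsto a\cdot v^{\otimes(m-1)}$.
The \emph{tangent space} of a term $\tens p=a_1\otimes\cdots\otimes a_m$ is
\[
\set T(\tens p)\eqdef\sum_{j=1}^m a_1\otimes\cdots\otimes a_{j-1}\otimes\set V\otimes a_{j+1}\otimes\cdots\otimes a_m.
\]

\subsection{Two upper bounds}

\begin{lemma}[Sums of tangent vectors]\label{lem:tangent}
Let $\tens p_1,\ldots,\tens p_N$ be rank-one tensors over $\FF$.
Every $\tens T\in\sum_i\set T(\tens p_i)$ satisfies $\br(\tens T)\le N+r(\sum_i\tens p_i)$.
\end{lemma}

\begin{proof}
Write $\tens p_i=\bigotimes_ja_{ij}$. For suitable vectors $b_{ij}$,
\[
\tens T=\lim_{\varepsilon\to0}\frac1\varepsilon\Bigl(\sum_{i=1}^N\bigotimes_{j=1}^m(a_{ij}+\varepsilon b_{ij})-\sum_{i=1}^N\tens p_i\Bigr).\qedhere
\]
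\end{proof}

\begin{lemma}[Coset tensors]\label{lem:coset}
Let $G$ be a finite abelian group and let $\Lambda$ be a coset of a subgroup of $G^m$.
The indicator function of $\Lambda$, viewed as a tensor in $(\CC^G)^{\otimes m}$, has CP rank at most $|G|^{m/2}$.
If $G$ has exponent two, the same holds over $\RR$.
\end{lemma}

\begin{proof}
The tensor has $|\Lambda|$ nonzero entries.
It is also a linear combination of $|G|^m/|\Lambda|$ characters of $G^m$, and each character is a rank-one tensor.
One of these two numbers is at most $|G|^{m/2}$.
In exponent two the characters and the coefficients are real.
\end{proof}

\subsection{Adding general tangent spaces}
In this subsection $\FF=\CC$.

\begin{lemma}[Stationary increments]\label{lem:stationary}
Let $\set L\subseteq\set E$ be finite-dimensional vector spaces, let $\tau_v:\set V\to\set E$ be linear maps depending polynomially on $v\in\set V$, and let $k_0\ge1$.
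There are integers $k\in[k_0,k_0+n]$ and $\delta\in[0,n]$, and a subspace $\set M$ with $\set L\subseteq\set M\subseteq\set E$, such that:
\begin{enumerate}
\item for every $v$, the map $\set V\to\set E/\set M$ induced by $\tau_v$ has rank at most $\delta$;
\item for general $v_1,\ldots,v_k$, we have $\dim(\set L+\sum_{i=1}^k\tau_{v_i}\set V)\ge\dim\set M+k\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a subspace $\set U\subseteq\set E$, let $\delta_j(\set U)$ be the rank of $\tau_v$ modulo $\set U+\sum_{i\le j}\tau_{v_i}\set V$ for general $(v,v_1,\ldots,v_j)$.
These integers lie in $[0,n]$ and are nonincreasing in $j$.
Hence $\delta_k(\set L)=\delta_{k+1}(\set L)$ for some $k\in[k_0,k_0+n]$. Call this value $\delta$.

The subspace
\[
\set K(v;v_1,\ldots,v_k)\eqdef\tau_v^{-1}\Bigl(\set L+\sum_{i=1}^k\tau_{v_i}\set V\Bigr)
\]
defines a rational map to the Grassmannian of $(n-\delta)$-dimensional subspaces of $\set V$.
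It is symmetric in $v_1,\ldots,v_k$.
For general arguments, both $\set K(v;v_1,\ldots,v_k)$ and $\set K(v;v_2,\ldots,v_{k+1})$ lie in $\tau_v^{-1}(\set L+\sum_{i\le k+1}\tau_{v_i}\set V)$, which also has dimension $n-\delta$.
So they are equal.
Thus $\set K$ does not depend on $v_1$, and by symmetry it depends only on $v$.

Let $\set M$ be spanned by $\set L$ and all $\tau_v\set K(v)$, where $v$ ranges over the open set on which $\set K$ is regular.
The rank bound in (i) holds on this open set, and therefore everywhere.
Fix general $v_1,\ldots,v_k$.
The space $\set L+\sum_{i\le k}\tau_{v_i}\set V$ contains $\tau_v\set K(v)$ for general $v$, so by continuity it contains $\set M$.
It therefore equals $\set M+\sum_{i\le k}\tau_{v_i}\set V$, and $\delta_k(\set M)=\delta$.
Its dimension is $\dim\set M+\sum_{j<k}\delta_j(\set M)\ge\dim\set M+k\delta$.
\end{proof}

\begin{lemma}[Subspaces of small codimension]\label{lem:small-codim}
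Let $\set U\subseteq\Sym^m(\set V)$ have codimension $\ell$.
There are vectors $v_1,\ldots,v_k$, with $k\le2\ell^{1-1/m}$, such that
$\set U+\sum_i\set V\cdot v_i^{\otimes(m-1)}=\Sym^m(\set V)$.
\end{lemma}

\begin{proof}
Suppose $\ell>0$, and let $\varphi:\set V\to\Sym^m(\set V)/\set U$ send $v$ to the class of $v^{\otimes m}$.
Its image spans the quotient. Let $\delta$ be the dimension of the closure of the image.
Choose $v$ such that $\varphi(v)\ne0$ and $d\varphi_v$ has rank $\delta$.
Since $d\varphi_v(v)=m\varphi(v)\ne0$, there is a complement $\set H$ of $\ker d\varphi_v$ that contains $v$.
Then $\varphi(\set H)$ is Zariski dense in $\varphi(\set V)$, so it spans the quotient.
Hence $\ell\le\dim\Sym^m(\set H)\le\delta^m$.

Adding $\set V\cdot v^{\otimes(m-1)}$ to $\set U$ lowers the codimension by $\delta\ge\ell^{1/m}$.
By concavity, this lowers $\ell^{1-1/m}$ by at least $(1-1/m)\ell^{-1/m}\delta\ge1/2$.
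Repeating the step proves the lemma.
\end{proof}

\section{Frame tensors over finite fields}\label{sec:frames}

\subsection{Letters, forms, and frames}
We treat two cases at once:
\[
(q_1,q_2)=(4,5)\ \text{ if }\FF=\CC,\qquad(q_1,q_2)=(4,4)\ \text{ if }\FF=\RR.
\]
Two fields are used only so that the resulting dimensions $n$ are dense enough in the complex case.
Let $\KK_i$ be the field with $q_i^2$ elements and conjugation $z\mapsto z^{q_i}$.
A star denotes the conjugate transpose. Put
\[
R\eqdef\KK_1\times\KK_2,\qquad G_i\eqdef\KK_i^{t_i},\qquad G\eqdef G_1\times G_2,\qquad\mu\eqdef\{\zeta\in R:\zeta\zeta^*=1\}.
\]
All linear algebra over $R$ is done in each component separately.
A tuple in $G$ is \emph{independent} if it is linearly independent in both components.
A \emph{$k$-space} is the $R$-span of an independent $k$-tuple.
We call the $(m-1)$-spaces of $G$ \emph{blocks}.

A \emph{letter} is a $\mu$-orbit of vectors whose two components are both nonzero.
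We write $x$ for a letter and for any of its representatives.
The matrix $xx^*$ depends only on the letter, and it determines the letter.
Let $\set V$ have a basis $e_x$ indexed by the letters of $G$, so that
\begin{equation}\label{eq:n}
n=\prod_{i=1}^2\frac{q_i^{2t_i}-1}{q_i+1}.
\end{equation}
Asymptotic notation refers to $\min(t_1,t_2)\to\infty$ with $m$ fixed.
For $j\le k\le m$, a $j$-dimensional subspace of $G_i$ lies in $O(|G_i|^{k-j})$ subspaces of dimension $k$.
We will use the following elementary counts.
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item We have $|G|=O(n)$, and an $m$-space contains $O(1)$ letters.
\item For $k\le m$, all but $o(n^k)$ of the $k$-tuples of letters are independent. All but $o(n)$ letters are independent of a given block.
\item An independent $j$-tuple lies in $O(n^{m-j})$ $m$-spaces. Two letters $x$ and $x'\notin Rx$ lie together in $o(n^{m-1})$ $m$-spaces, uniformly in $x,x'$.
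\end{enumerate}

The \emph{form} of an independent tuple of letters $(x_1,\ldots,x_k)$ is $\Phi=\sum_jx_jx_j^*$.
We call $\Phi$ a \emph{$k$-form}, and we call the ordered independent $k$-tuples of letters with this form its \emph{frames}.
Every frame spans the column space of $\Phi$, which we call the \emph{span} of $\Phi$.
The \emph{frame tensor} of $\Phi$ is
\[
\tens u_\Phi\eqdef\sum_{(x_1,\ldots,x_k)\text{ a frame of }\Phi}e_{x_1}\otimes\cdots\otimes e_{x_k}\in\Sym^k(\set V).
\]
If the columns of $X$ represent one frame, then the columns of $XU$ represent a frame exactly when $UU^*=I$.
Thus the frames of $\Phi$ correspond to the ordered orthonormal bases of $R^k$, with each basis vector taken modulo $\mu$.

We need three standard facts about Hermitian spaces over the field with $q^2$ elements \cite[Chapter~10]{Taylor}.
Every nondegenerate Hermitian space has an orthonormal basis.
Such a space of dimension $k$ has $q^{k-1}(q^k-(-1)^k)$ unit vectors, and these vectors modulo scalars of norm one are its nonisotropic projective points.
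The proportion of invertible matrices among the Hermitian $k\times k$ matrices is
\begin{equation}\label{eq:invertible}
\prod_{j=1}^k\bigl(1+(-1)^jq^{-j}\bigr)\ge1-\frac1q.
\end{equation}

For an $m$-form $\Phi$, let $\set X_\Phi$ be the set of letters that occur in its frames.
For $x\in\set X_\Phi$, the matrix $\Phi_x\eqdef\Phi-xx^*$ is an $(m-1)$-form.

\begin{lemma}[Expansion in any one mode]\label{lem:expansion}
Let $\Phi$ be an $m$-form. For every mode $j$,
\begin{equation}\label{eq:expansion}
\tens u_\Phi=\sum_{x\in\set X_\Phi}\iota_j(e_x\otimes\tens u_{\Phi_x}).
\end{equation}
Distinct letters $x\in\set X_\Phi$ give forms $\Phi_x$ with distinct spans.
\end{lemma}

\begin{proof}
The frames of $\Phi$ with $x$ in position $j$ are obtained by inserting $x$ into the frames of $\Phi_x$. This gives \eqref{eq:expansion}.
In the coordinates above, $x$ is a unit vector of $R^m$ and the span of $\Phi_x$ is its orthogonal complement.
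Two unit vectors with the same orthogonal complement differ by an element of $\mu$.
\end{proof}

\subsection{Linear independence}

\begin{lemma}[Independence of the symmetrized terms]\label{lem:independent}
For every $m$-form $\Phi$, the tensors $e_x\cdot\tens u_{\Phi_x}$ with $x\in\set X_\Phi$ are linearly independent.
\end{lemma}

\begin{proof}
The tensor $e_x\cdot\tens u_{\Phi_x}$ is the indicator of the frames of $\Phi$ that contain $x$.
We show that the Gram matrix of these indicators is positive definite.

The letters of $\set X_\Phi$ correspond to pairs of nonisotropic points, one in each projective space $\mathbb P(\KK_i^m)$.
Let $A_i$ be the adjacency matrix of the orthogonality graph on the nonisotropic points of $\mathbb P(\KK_i^m)$.
This graph is regular of degree
\[
d_i=q_i^{m-2}\,\frac{q_i^{m-1}-(-1)^{m-1}}{q_i+1}\ge q_i^{m-2}\cdot(q_i-1)q_i^{m-3}>(m-1)\,q_i^{m-2},
\]
because $q_i\ge4$.
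Let $f$ be the number of frames of an $(m-2)$-form.
One letter lies in $md_1d_2f$ frames of $\Phi$.
Two distinct letters lie together in $m(m-1)f$ frames if they are orthogonal in both components, and in none otherwise.
The Gram matrix is therefore
\begin{equation}\label{eq:gram}
md_1d_2f\Bigl(I+(m-1)\frac{A_1}{d_1}\otimes\frac{A_2}{d_2}\Bigr).
\end{equation}

The matrix $A_i$ is a principal submatrix of the symmetric orthogonality matrix $B_i$ on all points of $\mathbb P(\KK_i^m)$.
Counting the points in one hyperplane and in the intersection of two shows that $B_i^2$ is $q_i^{2(m-2)}I$ plus a multiple of the all-ones matrix.
Since $B_i$ has constant positive row sums, its least eigenvalue is at least $-q_i^{m-2}$. The same then holds for $A_i$.
Hence the eigenvalues of $A_i/d_i$ lie in the interval $(-\frac1{m-1},1]$.
This interval is closed under multiplication, so \eqref{eq:gram} is positive definite.
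\end{proof}

Define
\[
\set L_\Phi\eqdef\Span\{e_x\cdot\tens u_{\Phi_x}:x\in\set X_\Phi\},\qquad
\set L\eqdef\bigoplus_{\Phi\text{ an $m$-form}}\set L_\Phi\subseteq\Sym^m(\set V).
\]
The sum is direct because different forms have no common frame.
Let $B$ be the number of blocks, and let $\kappa$ be the number of invertible Hermitian $(m-1)\times(m-1)$ matrices over $R$.
Each block is the span of exactly $\kappa$ forms.
By Lemma~\ref{lem:independent}, the space $\set L$ has a basis indexed by the pairs consisting of an $(m-1)$-form and a letter independent of its span.
By (C2),
\begin{equation}\label{eq:counts}
\kappa B=\frac{\dim\set L}{n}+o(n^{m-1}),\qquad B=(1+o(1))\frac{n^{m-1}}{b},
\end{equation}
where $b$ is the number of independent $(m-1)$-tuples of letters in one block.
Both $\kappa$ and $b$ are independent of $t_1,t_2$.

\subsection{Powers spanning the frame tensors of a block}
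Let $\set D\subseteq\set V^{\otimes(m-1)}$ be spanned by the tensors $e_{x_1}\otimes\cdots\otimes e_{x_{m-1}}$ with $(x_1,\ldots,x_{m-1})$ dependent.
By (C2), we have $\dim\set D=o(n^{m-1})$.
Fix a representative $\xi$ of each letter of $R^{m-1}$.
We write an ordered basis of a block as a matrix $a$ with $m-1$ columns. The letters of the block are then the $a\xi$.

\begin{lemma}[Power bases]\label{lem:powers}
There are $\FF$-valued characters $\chi_1,\ldots,\chi_\kappa$ of the additive group of Hermitian $(m-1)\times(m-1)$ matrices over $R$ with the following properties.
For an ordered basis $a$ of any block, put
\begin{equation}\label{eq:v}
v_i(a)\eqdef\sum_\xi\chi_i(\xi\xi^*)\,e_{a\xi}\qquad(1\le i\le\kappa).
\end{equation}
\begin{enumerate}
\item With $\Psi$ ranging over the invertible Hermitian matrices, the $\kappa\times\kappa$ matrix $(\chi_i(\Psi))$ is invertible, and
\[
v_i(a)^{\otimes(m-1)}\equiv\sum_\Psi\chi_i(\Psi)\,\tens u_{a\Psi a^*}\pmod{\set D}.
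\]
\item The tensor $v_\kappa(a)^{\otimes(m-2)}$ lies in the span of the $v_i(a)^{\otimes(m-2)}$ with $i<\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
The characters of a finite abelian group span all functions on it, and they are real when the group has exponent two.
So we can choose $\kappa$ characters whose restrictions to the invertible matrices are linearly independent.
The entry of $v_i(a)^{\otimes k}$ at $(a\xi_1,\ldots,a\xi_k)$ is $\chi_i(\sum_j\xi_j\xi_j^*)$.
Taking $k=m-1$ and grouping the independent tuples by their form gives (i).

For $k=m-2$, the matrix $\sum_j\xi_j\xi_j^*$ is singular in both components.
By \eqref{eq:invertible}, there are fewer than $\kappa$ such Hermitian matrices.
The restrictions of the $\chi_i$ to them are therefore linearly dependent.
After renumbering, the restriction of $\chi_\kappa$ is a linear combination of the others, which gives (ii).
\end{proof}

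\section{A large subspace of small border rank}\label{sec:subspace}

By \eqref{eq:counts}, using $\kappa$ powers in each block amounts to about $\dim\set L/n$ terms.
We now save one term in a positive fraction of the blocks, while losing much less of $\set L$.
Let $h$ be the number of $(m-1)$-spaces in $R^m$.

\begin{proposition}[Saving one term in each marked block]\label{prop:subspace}
Fix $0<\eta<1/2$. There is a subspace $\set L'\subseteq\set L$ such that
\begin{equation}\label{eq:loss}
\dim\set L-\dim\set L'\le(3h^2\eta^2+o(1))\,n^m,
\end{equation}
and every $\tens S\in\set L'$ satisfies, over $\FF$,
\begin{equation}\label{eq:gain}
\br(\tens S)\le\frac{\dim\set L}{n}-\Bigl(\frac{\eta}{2b}-o(1)\Bigr)n^{m-1}.
\end{equation}
The error terms may depend on $\eta$, but not on $\tens S$.
\end{proposition}

\begin{proof}
\emph{Step 1: the marked blocks.}
Let $\pi:G\to R^\nu$ be the projection to the first $\nu$ coordinates in each component.
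We call the $(m-1)$-spaces of $R^\nu$ \emph{colors} and denote their number by $C$.
Fix $\nu$ so large that $2\cdot16^{m-\nu}\le\eta^2$ and $C\ge1/\eta$.
A block or an $m$-space of $G$ is \emph{regular} if $\pi$ is injective on it.
The color of a regular block is its image.
Uniformly random vectors $z_1,\ldots,z_m\in R^\nu$ are dependent with probability at most $2\cdot16^{m-\nu}$.
So the irregular blocks and the irregular $m$-spaces each form a proportion at most $\eta^2+o(1)$.

Mark $\lceil\eta C\rceil\le2\eta C$ colors uniformly at random.
Two given colors are both marked with probability at most $4\eta^2$.
We can therefore fix a marking for which a proportion at most $2h^2\eta^2$ of the $m$-spaces of $R^\nu$ contain two marked colors.
A regular block is \emph{marked} if its color is marked.
An $m$-space of $G$ is \emph{good} if it is regular and contains at most one marked block.

All colors have equally many regular blocks above them, and all $m$-spaces of $R^\nu$ have equally many regular $m$-spaces above them.
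Hence, for large $t_1,t_2$, at least $\eta B/2$ blocks are marked.
The proportion of $m$-spaces that are not good is at most $3h^2\eta^2+o(1)$.
Let $\set L'$ be the sum of the $\set L_\Phi$ for which the span of $\Phi$ is good.
All $m$-spaces contribute equally to $\dim\set L\le n^m$, so \eqref{eq:loss} holds.

\smallskip
\emph{Step 2: the terms.}
Fix an ordered basis of each color.
For a regular block, let $a$ be the unique lift of this basis, and write $v_i=v_i(a)$.
We assign to the block the following rank-one terms:
\begin{align}
&v_i^{\otimes m}&&(1\le i\le\kappa)&&\text{if the block is unmarked,}\label{eq:unmarked}\\
&v_i\otimes v_\kappa\otimes v_i^{\otimes(m-2)}&&(1\le i<\kappa)&&\text{if the block is marked.}\label{eq:marked}
\end{align}
Let $\tens p_1,\ldots,\tens p_N$ be all these terms. Then $N\le\kappa B-\eta B/2$. Put
\[
\set Y\eqdef\sum_{l=1}^N\set T(\tens p_l)+\sum_{j=1}^m\iota_j(\set V\otimes\set D).
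\]

\smallskip
\emph{Step 3: border rank in $\set Y$.}
As a block runs through the regular blocks of one color, its basis $a$ runs through a coset of $(\ker\pi)^{m-1}$ in $G^{m-1}$.
The coefficients in \eqref{eq:v} do not depend on $a$.
Therefore $\sum_l\tens p_l$ is a linear combination of a bounded number of tensors
\[
\sum_ae_{a\xi_1}\otimes\cdots\otimes e_{a\xi_m},
\]
one for each color and each choice of $\xi_1,\ldots,\xi_m$.
The map $a\mapsto(a\xi_1,\ldots,a\xi_m)$ is a group homomorphism.
It sends the coset onto a coset in $G^m$, with fibers of equal size.
So each displayed tensor is a multiple of the image of a coset tensor under a linear map $\FF^G\to\set V$ in each mode.
Lemma~\ref{lem:coset} and (C1) give
\[
r\Bigl(\sum_l\tens p_l\Bigr)=O(n^{m/2})=o(n^{m-1}),
\]
since $m\ge3$.
Every element of $\iota_j(\set V\otimes\set D)$ has CP rank at most $\dim\set D=o(n^{m-1})$.
By Lemma~\ref{lem:tangent}, every element of $\set Y$ has border rank at most $N+o(n^{m-1})$.
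By \eqref{eq:counts}, this is the bound \eqref{eq:gain}.

\smallskip
\emph{Step 4: the inclusion $\set L'\subseteq\set Y$.}
For an unmarked regular block, \eqref{eq:unmarked} and Lemma~\ref{lem:powers}(i) show that every $(m-1)$-form $\Theta$ spanning the block satisfies
\begin{equation}\label{eq:all-modes}
\iota_j(\set V\otimes\tens u_\Theta)\subseteq\set Y\qquad(1\le j\le m).
\end{equation}
For a marked block, varying the second factor in \eqref{eq:marked} gives $\iota_2(\set V\otimes v_i^{\otimes(m-1)})\subseteq\set Y$ for $i<\kappa$.
Varying the first factor gives $\set V\otimes v_\kappa\otimes v_i^{\otimes(m-2)}\subseteq\set Y$ for $i<\kappa$.
By Lemma~\ref{lem:powers}(ii), it follows that $\iota_1(\set V\otimes v_\kappa^{\otimes(m-1)})\subseteq\set Y$.
Thus, for every $i\le\kappa$, there is one mode $j(i)$ such that
\begin{equation}\label{eq:one-mode}
\iota_{j(i)}(\set V\otimes v_i^{\otimes(m-1)})\subseteq\set Y.
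\end{equation}

Now let $\Phi$ be an $m$-form with good span $W$. All blocks in $W$ are regular.
If no $\Phi_x$ spans a marked block, then $\set L_\Phi\subseteq\set Y$ by \eqref{eq:all-modes}.
Otherwise some $\Phi_x$ spans the unique marked block $A$ in $W$, and this letter $x$ is unique by Lemma~\ref{lem:expansion}.
Let $a$ be the chosen basis of $A$, and consider the $\kappa$ forms
\[
\Phi(\Psi)\eqdef a\Psi a^*+xx^*\qquad(\Psi\text{ invertible Hermitian}).
\]
They all have span $W$, and one of them is $\Phi$.
In the expansion \eqref{eq:expansion} of $\tens u_{\Phi(\Psi)}$, every term except that of $x$ comes from an unmarked regular block.
By \eqref{eq:all-modes}, we get, for \emph{every} mode $j$,
\[
\tens u_{\Phi(\Psi)}\equiv\iota_j(e_x\otimes\tens u_{a\Psi a^*})\pmod{\set Y}.
\]
Fix $i$, take $j=j(i)$, multiply by $\chi_i(\Psi)$, and sum over $\Psi$.
Lemma~\ref{lem:powers}(i) and \eqref{eq:one-mode} give
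\[
\sum_\Psi\chi_i(\Psi)\,\tens u_{\Phi(\Psi)}\equiv\iota_{j(i)}(e_x\otimes v_i^{\otimes(m-1)})\equiv0\pmod{\set Y}.
\]
Since $(\chi_i(\Psi))$ is invertible, every $\tens u_{\Phi(\Psi)}$ lies in $\set Y$. In particular $\tens u_\Phi\in\set Y$.
Finally, summing \eqref{eq:expansion} over $j$ gives
\[
e_x\cdot\tens u_{\Phi_x}=m\,\tens u_\Phi-\sum_{x'\in\set X_\Phi\setminus\{x\}}e_{x'}\cdot\tens u_{\Phi_{x'}}.
\]
The terms with $x'\ne x$ lie in $\set Y$ by \eqref{eq:all-modes}. Hence $\set L_\Phi\subseteq\set Y$.
\end{proof}

\section{Completion by general powers}\label{sec:completion}

The saving in \eqref{eq:gain} is useful only if the quotient $\Sym^m(\set V)/\set L$ can be filled at the full rate of $n$ dimensions per power.
This is false for arbitrary subspaces, but we show that it holds for $\set L$.
In this section we work over $\CC$, and we complexify $\set V$ and $\set L$ in the real case.

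\subsection{Tangent spaces at random sign vectors}
Let $\set I$ be the set of independent $m$-element sets of letters, and give $\set E\eqdef\CC^{\set I}$ its standard inner product.
Recording the entries indexed by $\set I$ defines a surjection $\rho:\Sym^m(\set V)\to\set E$.
By (C2), its kernel has dimension $o(n^m)$.
It is injective on $\set L$, and we identify $\set L$ with its image.
Put $\tau_v(a)\eqdef\rho(a\cdot v^{\otimes(m-1)})$.
The entry of $\tau_v$ in row $I$ and column $x$ is $v^{I\setminus x}\eqdef\prod_{y\in I\setminus\{x\}}v_y$ if $x\in I$, and zero otherwise.

Let $P$ be the orthogonal projection of $\set E$ onto $\set L^\perp$, and put
\[
\Gamma_v\eqdef\tau_v^*P\tau_v,\qquad\gamma\eqdef\frac mn\dim\set L^\perp.
\]
Here the star is the complex adjoint. We write $\|\cdot\|$ for the Frobenius norm.

\begin{lemma}[Approximate isotropy]\label{lem:isotropy}
Let the coordinates of $v$ be independent uniform signs. Then
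\[
\EE\,\tau_v\tau_v^*=m\cdot\mathrm{id}_{\set E},\qquad\EE\,\|\Gamma_v-\gamma\cdot\mathrm{id}_{\set V}\|^2=o(n^{2m-1}).
\]
\end{lemma}

\begin{proof}
The expectation of $v^{I\setminus x}v^{I'\setminus x'}$ is one if $I\setminus\{x\}=I'\setminus\{x'\}$, and zero otherwise.
This gives the first identity. For the second, write
\begin{equation}\label{eq:Gamma}
\Gamma_v(x,x')=\sum_{I\ni x,\ I'\ni x'}P(I,I')\,v^{I\setminus x}v^{I'\setminus x'}.
\end{equation}
We have $|P(I,I')|\le1$.
Since $\set L=\bigoplus\set L_\Phi$, we also have $P(I,I')=0$ unless $I$ and $I'$ have the same form.

If $x\ne x'$ and $I\setminus\{x\}=I'\setminus\{x'\}$, the forms of $I$ and $I'$ differ by $xx^*-x'x'^*\ne0$.
So $\EE\,\Gamma_v$ is diagonal.
The group $\mathrm{GL}(G_1)\times\mathrm{GL}(G_2)$ preserves $\set L$ and is transitive on letters, so the diagonal entries are equal.
Their sum is $m\tr P$. Hence $\EE\,\Gamma_v=\gamma\cdot\mathrm{id}_{\set V}$.

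Group the nonzero terms of \eqref{eq:Gamma} by the common span $W$ of $I$ and $I'$.
By (C1), each $m$-space $W$ containing $x$ and $x'$ contributes a random variable of absolute value $O(1)$.
Fix $x$. By (C1) and (C3), for every sign vector $v$,
\[
\sum_{x'}|\Gamma_v(x,x')|=O(n^{m-1}),\qquad\max_{x'\notin Rx}|\Gamma_v(x,x')|=o(n^{m-1}).
\]
Therefore $\sum_{x'\notin Rx}|\Gamma_v(x,x')|^2=o(n^{2m-2})$.

There remain $O(1)$ letters $x'\in Rx$.
For these, the contribution of $W$ depends only on the signs $v_y$ with $y\in W$ and $(x,y)$ independent.
The contributions of two $m$-spaces are independent random variables unless the spaces share such a letter $y$.
By (C3), the number of pair of spaces that do share one is $O(n\cdot n^{m-2}\cdot n^{m-2})$.
So $\Gamma_v(x,x')$ has variance $O(n^{2m-3})$.
Summing over the $n$ letters $x$ completes the proof.
\end{proof}

\subsection{Filling the quotient}

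\begin{proposition}[Completion without leading-order loss]\label{prop:completion}
There are $k\le(D-\dim\set L)/n+n+1$ vectors $v_1,\ldots,v_k$ such that
$\set L+\sum_i\set V\cdot v_i^{\otimes(m-1)}$ has codimension $o(n^m)$ in $\Sym^m(\set V)$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:stationary} to $\set L\subseteq\set E$ and $\tau_v$, with $k_0=\lfloor\dim\set L^\perp/n\rfloor+1$.
We obtain $k$, $\delta$, and $\set M$.
Since $\dim\set L^\perp\le D-\dim\set L$, the integer $k$ satisfies the stated bound.

Let $Q$ be the orthogonal projection onto $\set M^\perp\subseteq\set L^\perp$.
For every $v$, the positive semidefinite matrix $\tau_v^*Q\tau_v$ has rank at most $\delta$ and is bounded above by $\Gamma_v$.
If $Z_v$ is the orthogonal projection onto its image, then
\[
\tr(\tau_v^*Q\tau_v)\le\tr(Z_v\Gamma_v)\le\delta\gamma+\sqrt n\,\|\Gamma_v-\gamma\cdot\mathrm{id}_{\set V}\|.
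\]
Taking expectations over sign vectors and using Lemma~\ref{lem:isotropy} gives $m\dim\set M^\perp\le\delta\gamma+o(n^m)$. Thus
\[
\dim\set M^\perp\le\frac\delta n\dim\set L^\perp+o(n^m)\le k\delta+o(n^m).
\]
By Lemma~\ref{lem:stationary}(ii), for general $v_i$ the space $\set L+\sum_i\tau_{v_i}\set V$ has codimension at most $\dim\set M^\perp-k\delta\le o(n^m)$ in $\set E$.
Since $\ker\rho$ has dimension $o(n^m)$, the proposition follows.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The dimensions given by the construction}

\begin{proposition}[The combined count]\label{prop:combined}
There is $0<c<1$, depending only on $m$ and $\FF$, such that the following holds for $n$ as in \eqref{eq:n} and all sufficiently large $t_1,t_2$.
The set
\[
\Bigl\{\tens S\in\Sym^m(\FF^n):\br(\tens S)\le(1-c)\frac{n^{m-1}}{m!}\Bigr\}
\]
is the whole space if $\FF=\CC$, and contains a nonempty Euclidean open set if $\FF=\RR$.
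\end{proposition}

\begin{proof}
Fix $0<\eta<1/2$ so small that
\[
3h^2\eta^2\le1,\qquad2(3h^2\eta^2)^{2/3}\le\frac{\eta}{4b},\qquad c\eqdef\frac{m!\,\eta}{5b}<1.
\]
This is possible because $h$ and $b$ do not depend on $\eta$.
Let $\set L'$ be given by Proposition~\ref{prop:subspace}, and take the vectors of Proposition~\ref{prop:completion}.
By \eqref{eq:loss}, the space $\set L'+\sum_i\set V\cdot v_i^{\otimes(m-1)}$ has codimension at most $(3h^2\eta^2+o(1))n^m$.
Since $1-1/m\ge2/3$, Lemma~\ref{lem:small-codim} fills the rest with at most $(\eta/(4b)+o(1))n^{m-1}$ further vectors.
So, for some
\[
k\le\frac{D-\dim\set L}{n}+\Bigl(\frac{\eta}{4b}+o(1)\Bigr)n^{m-1},
\]
the polynomial map
\[
\set L'\times\set V^k\to\Sym^m(\set V),\qquad(\tens S',v_1,\ldots,v_k)\mapsto\tens S'+\sum_{i=1}^kv_i^{\otimes m}
\]
has surjective differential at some complex point.
This is a Zariski-open condition, so in the real case it also holds at a real point.
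The image is therefore dense if $\FF=\CC$, and contains an open set if $\FF=\RR$.
By \eqref{eq:gain}, each tensor in the image has border rank at most
\[
\frac Dn-\Bigl(\frac{\eta}{4b}-o(1)\Bigr)n^{m-1}.
\]
Since $D/n=(1+o(1))n^{m-1}/m!$, this is at most $(1-c)n^{m-1}/m!$ for large $t_1,t_2$.
The tensors with a given upper bound on border rank form a closed set, which finishes the complex case.
\end{proof}

\subsection{Arbitrary large dimensions and the threshold}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Take $c$ from Proposition~\ref{prop:combined} with $\FF=\CC$, and choose $\varepsilon>0$ with $(1+\varepsilon)^{m-1}(1-c)\le1-c/2$.
The dimensions in \eqref{eq:n} are the numbers $n'=(16^{t_1}-1)(25^{t_2}-1)/30$.
The ratio $\log16/\log25$ is irrational, so the multiples of $\log16$ are dense modulo $\log25$.
It follows that, for every sufficiently large $n$, one of these numbers satisfies $n\le n'\le(1+\varepsilon)n$, with $t_1,t_2$ as large as Proposition~\ref{prop:combined} requires.

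Each $\tens S\in\Sym^m(\CC^n)$ is the image of a tensor in $\Sym^m(\CC^{n'})$ under a coordinate projection, and projection does not increase border rank. Hence
\[
\br(\tens S)\le(1-c)\frac{(1+\varepsilon)^{m-1}n^{m-1}}{m!}\le\Bigl(1-\frac c2\Bigr)g,
\]
because $g\ge n^{m-1}/m!$. Take $c_m=c/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
The variety $\sigma_{g-1}$ has dimension at most $n(g-1)<D$, and $\bs\ge g$ outside it. Apply Theorem~\ref{thm:bound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
We use the fact that secant varieties increase strictly until they fill the ambient space.
Indeed, if two consecutive ones coincide, then they are stable under adding rank-one terms, and these terms span the space.
In particular, a general tensor of $\sigma_k$ has $\bs=k$ for $k\le g$.

Let $\Sigma_k$ be the variety of tensors with $\br\le k$.
A general tensor of $\sigma_k$ has $\br<k$ exactly when $\sigma_k\subseteq\Sigma_{k-1}$.
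Adding one power shows that this inclusion for $k$ implies the inclusion for $k+1$.
So the values $k\le g$ for which equality holds form an interval $[1,k_*]$.
Theorem~\ref{thm:bound} gives $k_*\le(1-c_m)g$.

For the lower bound, put $n_0=\lfloor n/m\rfloor$ and $k=\lceil n_0^m/n\rceil\le g$.
Restrict the $m$ modes to $m$ disjoint sets of $n_0$ coordinates.
A general sum of $k$ powers then becomes a general sum of $k$ rank-one tensors in $(\CC^{n_0})^{\otimes m}$.
In that space, the tensors of border rank at most $k-1$ form a variety of dimension at most $(k-1)mn_0<n_0^m$.
By the fact above, the restricted tensor has border rank $k$. Hence $k_*\ge k$.
\end{proof}

\subsection{The real case}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Apply Proposition~\ref{prop:combined} with $\FF=\RR$ and $n=(16^{t_1}-1)(16^{t_2}-1)/25$.
It gives a nonempty open set on which the real CP border rank is at most $(1-c)g$.
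Remove from it the real points of the proper complex subvariety $\sigma_{g-1}$.
The remaining set is open and nonempty.
On it, the complex symmetric border rank is at least $g$, and so is the real one.
\end{proof}

\section{Conclusions}\label{sec:conclusions}

In every order $m\ge3$ and all large dimensions, a general symmetric tensor can be approximated arbitrarily well with fewer terms when the terms are allowed to be nonsymmetric, and the saving is a constant fraction.
One consequence concerns equations.
For $(1-c_m)g\le k<g$, the variety $\sigma_k$ is a proper subvariety of $\Sym^m(\CC^n)$, yet every equation for CP border rank at most $k$ vanishes on all of $\Sym^m(\CC^n)$.
In this range, no nonzero equation of $\sigma_k$ is inherited from the corresponding secant variety of the Segre variety.

Counting parameters shows that a general symmetric tensor has $\br\ge D/(mn)$.
For fixed $m$ and large $n$, the ratio $\br/g$ for a general symmetric tensor therefore lies between $1/m-o(1)$ and $1-c_m$.
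We have made no attempt to optimize $c_m$, and the true size of this ratio is unknown.
The corresponding question for exact decompositions also remains.

\begin{problem}
Fix $m\ge3$ and let $\tens S\in\Sym^m(\CC^n)$ be general.
Does $\br(\tens S)/g$ converge as $n\to\infty$, and to which limit?
Is $r(\tens S)<s(\tens S)$ for all sufficiently large $n$?
\end{problem}

\end{document}
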